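\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}

\title[Growth and decay of thermal solitons]{Growth and Decay of Solitons in the Thermal Field of a Lennard-Jones Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nearest-neighbour Lennard-Jones chain is considered in Gibbs equilibrium at any positive temperature and pressure. It is proved that a particle found with a large kinetic energy $E$ belongs, with overwhelming probability, to a kink soliton. The soliton has grown by absorbing thermal energy, and afterwards it decays symmetrically. At a distance of $n$ sites its energy is $\sqrt{E^2-D|n|}+O(E^{0.99})$, where $D$ is the equilibrium variance of $U-rU'$ and $U$ is the bond potential. The law is proved down to any fixed fraction of $E$ above one half, that is, over distances of order $E^2$ and times of order $E^{3/2}$.
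\end{abstract}
\maketitle

\section*{Introduction}

Thermal motion of a cold crystal is described by phonons, each of which is spread over the whole lattice. A chain with steep repulsion also carries excitations of the opposite kind: kinks, or solitons, in which a large momentum is handed from one particle to the next. In Ref.~\cite{M} such waves were observed numerically in a hot Lennard-Jones chain of 200 particles. They persisted in equilibrium, grew at the expense of the background, and produced peaks in the tail of the energy distribution. Related simulations are reported in Ref.~\cite{M2}.

Rigorous results on these waves concern a chain at rest. Solitary waves exist \cite{FW}, and at high energy they approach a sequence of hard collisions \cite{FM}. In Ref.~\cite{HM} high-energy waves were proved to be orbitally stable under perturbations of small total $\ell^2$ norm. A thermal field is not such a perturbation.

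At positive temperature, quasiparticles have been followed rigorously in the integrable Toda lattice \cite{Ag}, where they do not decay. The Toda integrals are also adiabatic invariants of the FPU chain at low temperature \cite{GMMP}. For damping in non-integrable chains there are approximate Langevin theories \cite{AMGB,UTV} and a formal modulation theory for weakly random springs \cite{HMWW}. The drag on a foreign particle moving along a harmonic chain was calculated in Ref.~\cite{MYOR}. None of these works settles how far a soliton travels through the thermal field of the Hamiltonian chain itself, or at what rate it exchanges energy with that field.

The purpose of this paper is to answer both questions for solitons of high energy, with proofs and with the exact constant. The temperature need not be small, and no noise or friction is added to the equations.

\section{Basic Statements}

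The chain consists of unit masses with positions $x_j$ and velocities $p_j$, $|j|\le N$. Nearest neighbours interact through
\begin{equation}
U(r)=r^{-12}-2r^{-6},
\end{equation}
and a constant pressure $P>0$ acts at the ends. With $r_j=x_{j+1}-x_j$,
\begin{equation}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=U'(r_j)-U'(r_{j-1}),
\end{equation}
where $U'(r_N)$ and $U'(r_{-N-1})$ stand for $-P$. The flow is global and preserves the Gibbs measure $\mu$ at temperature $\theta>0$. Under $\mu$ all $p_j$ and $r_j$ are independent, with densities proportional to $e^{-p^2/2\theta}$ and $e^{-(U(r)+Pr)/\theta}$, $r>0$. Denote averages over $\mu$ by $\langle\cdot\rangle$ and put
\begin{equation}
\begin{gathered}
f(r)=U(r)-rU'(r)=13r^{-12}-14r^{-6},\\
D=\langle f^2\rangle-\langle f\rangle^2\in(0,\infty),\qquad \ell=\langle r\rangle .
\end{gathered}
\end{equation}

We study the tail of the Gibbs distribution. The initial state is drawn from $\mu$ conditioned on
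\begin{equation}\label{cond}
p_0\ge V_0:=\sqrt{2E}.
\end{equation}
Such a state is obtained from an unconditioned one by resampling $p_0$ alone. The solution with the unconditioned data is called the \emph{reference solution} and is written $x_j^0,r_j^0,p_j^0$.

Throughout, $E$ is large, $A=(\ln E)^2$, and $V$ is a number in $[V_0/2,2V_0]$. The symbol $O_*(y)$ means a quantity bounded by $A^Cy$ for some constant $C$. The sign $\approx$ means equality up to $O_*(V^{-1/6})$. A quantity is \emph{negligible} if it is $O(E^{-M})$ for every $M$. We write $y_\pm=\max(\pm y,0)$.

A function of a fixed number of lengths in $[1/(2A),7A]$ and velocities in $[-3A,3A]$ is \emph{tame} if it and its derivatives of each fixed order are $O_*(1)$. It may depend on $V$ and $E$. Before averaging a tame function we multiply it by a smooth cutoff, the same in every length and in every velocity, equal to one for lengths in $[1/A,A]$ and velocities in $[-A,A]$.

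\section{Results and Discussions}

\begin{theorem}
Fix $\theta,P>0$, $0<\eta<3/4$ and $k>2$. Let $E^2/D\le N\le E^k$, and put
\[
n_*=\lfloor(3/4-\eta)E^2/D\rfloor,\qquad \mathcal E(n)=\sqrt{E^2-D|n|}.
\]
Given \eqref{cond}, outside an event of negligible conditional probability there are increasing times $s_n$, $|n|\le n_*$, with $s_0=0$, such that
\begin{align}
\tfrac12p_n(s_n)^2&=\mathcal E(n)+O(E^{0.99}),\label{law}\\
s_n&=\sgn(n)\,\frac{2\sqrt2\,\ell}{3D}\bigl(E^{3/2}-\mathcal E(n)^{3/2}\bigr)+O(E^{1.49}).\label{time}
\end{align}
Moreover, for $s_{n-1}\le t\le s_n$:
\begin{enumerate}
\item the pair $n-1,n$ has energy $\frac12(p_{n-1}^2+p_n^2)+U(r_{n-1})=\mathcal E(n)+O(E^{0.99})$;
\item the two nearest particles on each side of the pair have speeds at most $3A$;
\item no particle outside the pair has kinetic energy above $E-\mathcal E(n)+O(E^{0.99})$.
\end{enumerate}
The constants depend only on $\theta,P,\eta,k$.
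\end{theorem}

The law has a simple interpretation. A soliton of speed $V$ gives the $n$th thermal particle a kick $(f(r_n)-f(r_{n-1}))/V$. Half the mean square of this kick is $D/V^2=D/(2\mathcal E)$, which is the loss per site in \eqref{law}. The factor $V^{-2}$ has the same origin as in Bohr's theory of stopping \cite{B}. The random energy exchange per site is of order $V^{-1}$, however, so the proof must control the dynamics beyond that order.

We first describe one collision. Then we show that the soliton meets an undisturbed thermal field and is not overtaken from behind. Finally we compute its change of speed and average it along the path.

\subsection{Equilibrium bounds}

\begin{lemma}\label{gibbs}
Outside an event of negligible probability, for all $|t|\le E^3$:

\textup{(a)} $|p_j^0|\le A$ and $1/A\le r_j^0\le A$ for all $j$;

\textup{(b)} the conditioned solution satisfies
\[
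Z:=\sum_j(p_j^2/2-A)_++\sum_j(U(r_j)-A)_+\le E+A .
\]
\end{lemma}

\begin{proof}
We use stationarity, as in Ref.~\cite{LLL}. For locally Lipschitz $\Phi\ge0$,
\[
\Bigl\langle\sup_{|t|\le E^3}\Phi\Bigr\rangle\le\langle\Phi\rangle+2E^3\langle|\dot\Phi|\rangle .
\]
For (a), take $\Phi=e^{p_j^2/4\theta}$ and $\Phi=e^{(U(r_j)+Pr_j)/2\theta}$, apply Markov's inequality and sum over $j$.

For (b), take $\Phi=e^{(1-1/E)Z/\theta}$. This is a product of independent factors with means $1+O(\sqrt E e^{-A/2\theta})$, so $\langle\Phi\rangle\le2$. Under the weight $\Phi$ the moments of $p_j$ and $U'(r_j)$ are bounded by powers of $E$, and hence so is $\langle|\dot\Phi|\rangle$. Thus (b) fails on a set of $\mu$-measure at most $E^Ce^{-E/\theta-A/2\theta}$. It remains to divide by $\mu(p_0\ge V_0)\ge C^{-1}E^{-1/2}e^{-E/\theta}$.
\end{proof}

From now on both conclusions are assumed.

\subsection{One collision}

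\emph{Stage} $n\ge1$ is the collision of the particles $n-1$ and $n$. It starts at $s_{n-1}$ and ends at the first later time $s_n$ at which $\dot r_{n-1}>0$ and $r_{n-1}=r_n$. Put $m_n=r_n(s_n)$.

During stage $n$ write $r=r_{n-1}$, and let $v>u$ be the roots of
\begin{equation}\label{roots}
(\lambda-p_{n-1})(\lambda-p_n)=U(r).
\end{equation}
For an isolated pair these would be the conserved asymptotic velocities. The pair has energy $(v^2+u^2)/2$. Set
\[
w=v-u=\sqrt{\dot r^2+4U(r)},\qquad \chi=\dot r/w,\qquad q=p_{n+1}-u .
\]
Direct calculation gives
\begin{gather}
p_n=u+\tfrac12(w+\dot r),\qquad p_{n-1}=u+\tfrac12(w-\dot r),\label{pp}\\
\begin{aligned}
\dot v&=\tfrac12(1+\chi)U'(r_n)-\tfrac12(1-\chi)U'(r_{n-2}),\\
\dot u&=\tfrac12(1-\chi)U'(r_n)-\tfrac12(1+\chi)U'(r_{n-2}).
\end{aligned}\label{vu}
\end{gather}

The proof is a continuity argument. Lemmas~\ref{coll}--\ref{incr} concern any interval $[0,t^*]$, $t^*\le E^2$, on which, in each stage $n\le n_*$,
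\begin{equation}\tag{H}
\begin{gathered}
v\ge(1+\eta)^{1/4}\sqrt E,\qquad |u|\le3A,\\
|p_j|\le3A\quad(j\ge n-3,\ j\ne n-1,n),\\
1/(3A)\le r_j\le3A\quad(j\ge n-3,\ j\ne n-1).
\end{gathered}
\end{equation}
The constants do not depend on $t^*$. The pair contributes at least $v^2/2-3A$ to $Z$. Hence
\begin{equation}\label{others}
v^2/2\le E+4A,\qquad p_j^2/2\le E-v^2/2+5A\le E/2\quad(j\ne n-1,n).
\end{equation}
In particular $w$ is of order $V$.

We need the free two-body orbit, which also gives the wave shape in Ref.~\cite{HM}. Define $\rho=\rho(w)\asymp w^{-1/6}$ by $4U(\rho)=w^2$. Let
\[
S_w(r)=\int_\rho^r\bigl(1-4U(y)/w^2\bigr)^{-1/2}dy,
\]
and let $R_w$ be the inverse function, extended evenly. Rescaling gives $S_w(r)=r-\rho\, b(r/\rho)$, where
\[
b(z)=1-\int_1^zQ,\qquad Q(z)=\Bigl[(1-z^{-6})\Bigl(1+\frac{z^{-6}}{1-2\rho^6}\Bigr)\Bigr]^{-1/2}-1 .
\]
The function $Q$ and its derivatives in the parameter $\rho^6$ are integrable on $(1,\infty)$, and $zQ/(1+Q)$ is bounded. So, with $\delta(w)=\rho\,b(\infty)$ and uniformly in $\sigma$,
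\begin{equation}\label{free}
\begin{gathered}
\delta^{(i)}(w)=O(w^{-1/6-i})\quad(i=0,1,2),\\
R_w(\sigma)=|\sigma|+O(w^{-1/6}),\qquad \partial_wR_w(\sigma)=O(w^{-7/6}).
\end{gathered}
\end{equation}
Put $\Psi(r)=\int_r^\infty U$. Expanding the integrand on $(r,\infty)$ gives
\begin{equation}\label{tail}
S_w(r)=r-\delta(w)-2\Psi(r)/w^2+O_*(w^{-4}),\qquad r\ge1/(20A).
\end{equation}

\begin{lemma}\label{coll}
In stage $n$ the length $r$ decreases to a single minimum, at a time $t_n$, and then increases. With $w_n=w(t_n)$ and $\sigma(t)=\int_{t_n}^tw\,dt$,
\[
|\sigma|=S_{w_n}(r)+O_*(V^{-7/3}).
\]
\end{lemma}

\begin{proof}
The stage starts with $r\le3A$ and $\dot r<0$. Since $\dot r^2=w^2-4U(r)$, the derivative $\dot r$ vanishes only at $r=\rho(w)$, and there $\ddot r=-2U'(r)+O_*(1)>0$. This proves the first claim.

Let $\rho=\rho(w_n)$. By \eqref{vu}, $(w^2)^{\textstyle\cdot}=2\dot r\,(U'(r_n)+U'(r_{n-2}))$. So $w^2=w_n^2+O_*(r-\rho)$ on each monotone branch. Also $1-4U(r)/w_n^2\ge C^{-1}\min(1,(r-\rho)/\rho)$. Replacing $w$ by $w_n$ in $|d\sigma/dr|=(1-4U/w^2)^{-1/2}$ therefore causes an error
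\[
O_*\bigl(V^{-4}|U(r)|\,(r-\rho)\min(1,(r-\rho)/\rho)^{-3/2}\bigr).
\]
Its integrals over $r<2\rho$ and over $r>2\rho$ are both $O_*(V^{-2}\rho^2)=O_*(V^{-7/3})$.
\end{proof}

It follows that a stage lasts between $1/(CAV)$ and $CA/V$. In it $u$ and $v$ change by $O_*(1/V)$. From \eqref{free} and the integrals of \eqref{pp},
\begin{equation}\label{crude}
\begin{gathered}
r\approx|\sigma|,\qquad \int|\chi-\sgn\sigma|\,d\sigma\approx0,\\
r_n\approx r_n(s_{n-1})-\sigma_+,\qquad r_{n-2}\approx r_{n-2}(s_{n-1})+m_{n-1}-\sigma_- .
\end{gathered}
\end{equation}
The second relation follows from the first, because $\chi=dr/d\sigma$ and $|\chi|\le1+O(V^{-2})$.

More precisely, by \eqref{tail} the increment of $\sigma$ over the stage is $m_{n-1}+m_n-2\delta_n$, where
\begin{equation}\label{dn}
\delta_n=\delta(w_n)+\bigl(\Psi(m_{n-1})+\Psi(m_n)\bigr)/w_n^2+O_*(V^{-7/3}).
\end{equation}
Integration of \eqref{pp} gives the exact identities
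\begin{gather}
r_n(t)=m_n+\tfrac12\bigl(\sigma(s_n)-\sigma+m_n-r\bigr)-\int_t^{s_n}q\,dt,\label{rn}\\
r_n(s_{n-1})=2m_n-\delta_n-\int_{s_{n-1}}^{s_n}q\,dt,\label{gap}\\
x_n(s_n)-x_{n-1}(s_{n-1})=\delta_n+\int_{s_{n-1}}^{s_n}v\,dt.\label{path}
\end{gather}

At $s_n$ the pair changes. Mark the values just before and just after by $-$ and $+$. Equation \eqref{roots} gives $p_n=v^\pm+O_*(1/V)$ and
\begin{gather}
p_{n-1}=u^-+\frac{U(m_n)}{p_n-u^-},\qquad u^+=p_{n+1}-\frac{U(m_n)}{p_n-u^+},\label{ujump}\\
J_n:=v^+-v^-=\frac{U(m_n)\,(p_{n+1}-p_{n-1}-J_n)}{(v^+-p_{n+1})(v^--p_{n-1})}=O_*(V^{-2}).\label{vjump}
\end{gather}

\subsection{The field ahead of the soliton}

The next lemma is a propagation estimate of the type introduced in Ref.~\cite{MPPT}, here with a moving boundary.

\begin{lemma}\label{front}
Let $d_j=x_j-x_j^0$. In stage $n$ we have $d_j=O_*(V^{-2})$ and $\dot d_j=O_*(V^{-1})$ for $j\ge n+1$. For $j\ge n+2$ we have $\dot d_j=O_*(V^{-3})$.
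\end{lemma}

\begin{proof}
For $j\ge n+1$ the initial data of $d_j$ vanish. Up to the end of stage $n$,
\begin{equation}\label{lip}
|\ddot d_j|\le\Lambda\max(|d_{j-1}|,|d_j|,|d_{j+1}|),\qquad\Lambda=O_*(1).
\end{equation}
Let $\tau=O_*(1/V)$ bound the durations of the stages. Let $M$ be the supremum of $e^{j-n}|d_j(t)|$ over all stages $n$, all $t\le t^*$ in stage $n$, and all $j\ge n$. Two integrations give, for $j\ge n+1$,
\[
|d_j(t)|\le\sum_{i\le n}(n-i+1)\tau^2\Lambda Me^{-(j-1-i)}\le C\Lambda\tau^2Me^{-(j-n)} .
\]
The remaining difference $d_n$ changes by $O_*(1)$ during stage $n$. Thus $M\le C\Lambda\tau^2M+O_*(1)$, so $M=O_*(1)$ and $e^{j-n}d_j=O_*(V^{-2})$ for $j\ge n+1$. Inserting these two bounds in \eqref{lip} and integrating once gives the two bounds on $\dot d_j$.
\end{proof}

\subsection{The field behind the soliton}

The wake is out of equilibrium, and the energy left in it could conceivably gather into a second pulse. By \eqref{others} its particles are slower than the soliton. We must show that energy cannot travel appreciably faster than the particles do. We combine a localized energy, in the spirit of Ref.~\cite{DF}, with a virial correction.

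\begin{lemma}\label{rear}
In stage $n$, $U(r_{n-4})=O_*(1)$.
\end{lemma}

\begin{proof}
Take $V=V_0$. By (H) and \eqref{others}, $v-p_j\ge\gamma V$ for $j\le n-2$, with $\gamma=\gamma(\eta)>0$. Let $\kappa<1/2$ be a small constant; constants $C$ without a subscript do not depend on it. In stage $n$ put
\begin{gather*}
X=x_{n-1}(s_{n-1})+\int_{s_{n-1}}^tv\,dt,\qquad \varphi_j=e^{(x_j-X)/A},\\
e_j=\tfrac12p_j^2+U(r_{j-1})+1/\kappa,\qquad W=\sum\varphi_je_j .
\end{gather*}
All sums run over $j\le n-2$, and the potential term is omitted for $j=-N$. In the bulk, $\dot e_j=p_jU'(r_j)-p_{j-1}U'(r_{j-1})$ and $0\le\varphi_j-\varphi_{j-1}\le\varphi_jr_{j-1}/A$. Summation by parts gives
\[
\dot W\le-\frac{\gamma V}AW+\frac1A\sum\varphi_j|p_{j-1}|\,r_{j-1}|U'(r_{j-1})|+CW+O_*(1).
\]

Write $y=r_{j-1}$ and $F=(-U')_+$, and note that $y|U'(y)|\le24(U(y)+2)$. We bound $|p_{j-1}|\,y|U'(y)|$ in four cases.
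\begin{itemize}
\item If $y\ge1$, then $y|U'|\le3$, and the bound is $C\kappa Ve_j$.
\item If $|p_{j-1}|\le\kappa V$, the bound is again $C\kappa Ve_j$.
\item If $y<1$, $|p_{j-1}|>\kappa V$ and $U(y)+2\le\kappa^3V^2$, the bound is $C\kappa Ve_{j-1}$. Here $\varphi_j\le2\varphi_{j-1}$.
\item Otherwise $y\le C_\kappa V^{-1/6}$, and the bound is $C_\kappa V^{5/6}F(y)$.
\end{itemize}
Therefore
\begin{equation}\label{W}
\dot W\le\frac VA\Bigl[-(\gamma-C\kappa)W+C_\kappa V^{-1/6}\sum\varphi_jF(r_{j-1})\Bigr]+O_*(1).
\end{equation}

To remove the last sum, set $K=C_\kappa/\kappa$. Let $\tilde x$ be the Euclidean projection of $(x_j)_{j\le n-2}$ onto the convex set where all gaps are at least $KV^{-1/6}$, and let $\xi=x-\tilde x$. A \emph{cluster} is a maximal run of particles joined by gaps $\tilde r_j=KV^{-1/6}$.

The optimality conditions read $\xi_j=\nu_j-\nu_{j-1}$, with multipliers $\nu_j\ge0$ that vanish between clusters. So $\xi$ sums to zero on each cluster, is nonnegative at its left end, and is nonpositive at its right end. The true positions of a cluster thus lie between its extreme projected positions, and its true mean gap is at most $KV^{-1/6}$.

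Since $U\ge r^{-12}/2-2$, Jensen's inequality and Lemma~\ref{gibbs}(b) show that a cluster has $O_K(1)$ particles. Hence $\xi_j=O_K(V^{-1/6})$, and $\varphi$ is constant on a cluster up to a factor $1+o(1)$. A cluster with more than one particle has energy at least $V^2/C_K$. Consequently $B=\sum\varphi_j\xi_jp_j$ satisfies
\begin{equation}\label{B}
V|B|\le V\sum\varphi_j|\xi_jp_j|\le C_KV^{-1/6}W .
\end{equation}
By (H), the particle $n-2$ is a cluster by itself, so $\xi_{n-2}=0$.

The projection is Lipschitz. At almost every time a gap $\tilde r_j$ that takes its minimal value has zero derivative. Then $\dot\xi_j$ equals $p_j$ minus the mean velocity of its cluster, and $\sum\varphi_j\dot\xi_jp_j\le CW$. By \eqref{B}, $\sum\dot\varphi_j\xi_jp_j=o(W)$. Finally,
\[
\sum\varphi_j\xi_j\dot p_j=\sum\bigl[\varphi_j(\tilde r_{j-1}-r_{j-1})-(\varphi_j-\varphi_{j-1})\xi_{j-1}\bigr]U'(r_{j-1})+o(W).
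\]
On bonds shorter than $1$ use $\tilde r\ge KV^{-1/6}$ and $rF\le24(U+2)$. On the others $U'$ and $\tilde r-r$ are bounded. We obtain
\[
\dot B\le CW-KV^{-1/6}\sum\varphi_jF(r_{j-1}).
\]

Put $\widetilde W=W+\kappa VB/A=(1+o(1))W$. For small $\kappa$, \eqref{W} now shows that within a stage
\[
\frac{d\widetilde W}{dt}\le-\frac{\gamma V}{2A}\widetilde W+O_*(1).
\]
One stage thus multiplies $\widetilde W$ by at most $e^{-1/(CA^2)}$ and adds $O_*(1)$. At $s_n$ one more particle enters the sums. It has energy $O_*(1)$ and leaves the projection of the others unchanged. At the same moment all weights are multiplied by $1+O(V^{-1/6})$, by \eqref{path}. Since $W(0)=O_*(1)$, we get $W=O_*(1)$ throughout. The lemma follows, because $\varphi_{n-3}\ge e^{-C}$.
\end{proof}

\subsection{The change of speed}

We split the increment of $v$ in \eqref{vu} and \eqref{vjump} into the terms
\begin{equation}\label{Delta}
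\Delta_n=\int_{s_{n-1}}^{s_n}\frac{1+\chi}2U'(r_n)\,dt+J_n-\int_{s_n}^{s_{n+1}}\frac{1-\chi}2U'(r_{n-1})\,dt .
\end{equation}
Over any time interval, $v$ changes by the sum of those $\Delta_n$ whose two stages lie in the interval, plus $O_*(1/V)$. Let
\[
\omega_n=(r_{n-1}^0,p_n^0,r_n^0,p_{n+1}^0,r_{n+1}^0).
\]
A function of five such variables is called \emph{odd} if it changes sign when their order is reversed.

\begin{lemma}\label{incr}
For each $V$ there is an odd tame function $g$ with the following property. If $n\ge3$, $s_{n+1}\le t^*$, and $|v-V|\le V^{-11/12}$ in stages $n$ and $n+1$, then
\[
V^2\Delta_n=g(\omega_n)-V^{-1}f(r_n^0)\bigl(f(r_n^0)-f(r_{n-1}^0)\bigr)+O_*(V^{-13/12}).
\]
The right side is evaluated at time $s_n$.
\end{lemma}

\begin{proof}
Put $\delta=\delta(V)$, $a_j=2m_j-\delta$, $u_j=u(t_j)$, and
\[
\zeta=(a_{n-1},u_n,a_n,u_{n+1},a_{n+1}),\qquad a=a_n,\qquad q_0=u_{n+1}-u_n .
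\]
Call a quantity \emph{regular with leading part} $\Phi_0$ if it equals
\[
\Phi_0(\zeta)+V^{-1/6}\Phi_1(\zeta)+O_*(V^{-13/12}),
\]
where $\Phi_0,\Phi_1$ are tame and do not depend on the solution. By Taylor's formula, sums, products and tame functions of regular quantities are regular.

\emph{Step 1: $V^2\Delta_n$ is regular with leading part $f(a)q_0$.}
Integrate the equations for $u$ from $t_n$ and from $t_{n+1}$, and the equation for $p_{n+1}$ backwards from $s_n$. Use \eqref{crude}, \eqref{ujump} and $dt=(1+O_*(1/V))\,d\sigma/V$. Throughout stage $n$ this gives
\begin{equation}\label{vel}
\begin{aligned}
u&=u_n+V^{-1}\alpha_1(\sigma,\zeta)+O_*(V^{-7/6}),\\
q&=q_0+V^{-1}\alpha_2(\sigma,\zeta)+O_*(V^{-7/6}).
\end{aligned}
\end{equation}
The functions $\alpha_i$ are sums of a multiple of $U(a/2)$ and integrals of $U'(a_{n\pm1})$ and $U'(a-\sigma_+)$. They are smooth on each side of $\sigma=0$, with derivatives $O_*(1)$. Also $V/w=1+u_n/V+O_*(V^{-23/12})$.

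By Lemma~\ref{coll}, \eqref{free} and \eqref{tail}, $\sigma$ runs from $-(a_{n-1}-\delta)/2$ to $(a-\delta)/2$, with errors $O_*(V^{-7/6})$. By \eqref{rn},
\begin{equation}\label{rnY}
r_n=a-Y(\sigma)+V^{-1}q_0(\sigma-a/2)+O_*(V^{-7/6}),
\end{equation}
where $Y(\sigma)=\frac12(\sigma+R_V(\sigma)-\delta)$. The function $Y$ does not depend on $\zeta$. The difference $Y-\sigma_+$ is $O(V^{-1/6})$ everywhere, and it is $O_*(V^{-2})$ for $|\sigma|\ge1/(10A)$.

Let $\widetilde U=U-U(a)$. Since $(1+\chi)/2=(q-\dot r_n)/w$, integration by parts turns the first integral in \eqref{Delta} into
\begin{equation}\label{parts}
\frac{\widetilde U(r_n)}w\bigg|_{s_{n-1}}+\int\frac{qU'(r_n)}{w^2}\,d\sigma-\int\frac{\widetilde U(r_n)\dot w}{w^3}\,d\sigma-\frac{\widetilde U(m_n)}{w^-}.
\end{equation}
We examine the first three terms after multiplication by $V^2$.

For the first term, \eqref{free} and the assumption on $v$ give
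\[
V(\delta-\delta(w_n))=V\delta'(V)u_n+O_*(V^{-13/12}),\qquad V\delta'(V)=O(V^{-1/6}).
\]
So by \eqref{gap}, \eqref{dn} and \eqref{vel}, $V(r_n(s_{n-1})-a)$ is regular with leading part $-q_0(a_{n-1}+a)/2$. The first term is then regular with leading part $-q_0U'(a)(a_{n-1}+a)/2$.

By \eqref{vel} and \eqref{rnY}, the second term equals $q_0\int U'(a-Y)\,d\sigma$, plus $V^{-1}$ times a tame function, plus $O_*(V^{-7/6})$. Replacing $Y$ by $\sigma_+$ changes this integral by $V^{-1/6}$ times a tame function of $a$, which comes from $|\sigma|\le1/(10A)$, and by $O_*(V^{-2})$. So the second term is regular with leading part
\[
q_0\bigl[a_{n-1}U'(a)/2+U(a)-U(a/2)\bigr].
\]

In the third term $\dot w=\chi(U'(r_n)+U'(r_{n-2}))$. By \eqref{crude} this term is $V^{-1}$ times a tame function plus $O_*(V^{-7/6})$. Its leading part is zero.

Together the three terms have leading part
\begin{equation}\label{half}
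q_0\bigl[U(a)-U(a/2)-aU'(a)/2\bigr].
\end{equation}

Now use the symmetry $x_j(t)\mapsto-x_{2n-j}(-t)$. It exchanges stages $n$ and $n+1$, reverses $\zeta$, and changes the signs of $q_0$ and $\Delta_n$. Step 1 uses (H) only for the colliding pair and two particles on each side, so its assumptions are preserved. Hence the last term of \eqref{Delta} contributes another regular quantity with leading part \eqref{half}, together with the boundary term $+\widetilde U(m_n)/w^+$.

The two boundary terms at $s_n$ combine to $\widetilde U(m_n)(u^+-u^--J_n)/(w^+w^-)$. After multiplication by $V^2$ this is regular with leading part $q_0[U(a/2)-U(a)]$. By \eqref{ujump} and \eqref{vjump}, $V^2J_n$ is regular with leading part $q_0U(a/2)$. All the leading parts add up to $q_0[U(a)-aU'(a)]$. Thus
\begin{equation}\label{sym}
V^2\Delta_n=f(a_n)(u_{n+1}-u_n)+V^{-1/6}\Phi_1(\zeta)+O_*(V^{-13/12}).
\end{equation}
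Apply \eqref{sym} also to the reflected solution and take half the difference. This shows that $\Phi_1$ may be chosen odd.

\emph{Step 2: passage to the reference solution.}
By Lemma~\ref{front} and \eqref{ujump}, $r_j(s_{j-1})=r_j^0(s_{j-1})+O_*(V^{-2})$, and $q=\dot r_j^0+O_*(1/V)$ in stage $j$. So \eqref{gap} gives
\begin{equation}\label{aj}
a_j=r_j^0(s_j)+O_*(V^{-7/6}),\qquad j=n-1,n,n+1 .
\end{equation}

Next let $j=n$ or $n+1$, and write $c=a_{j-1}$. At time $s_{j-2}$ we have $p_j-p_j^0=O_*(V^{-3})$. Up to $O_*(V^{-7/6})$, there are three contributions to $u_j-p_j^0(t_j)$.
\begin{itemize}
\item Stage $j-1$ contributes $V^{-1}\int_0^{c/2}(U'(c)-U'(c-\sigma))\,d\sigma$, by \eqref{crude}.
\item The change of pair at $s_{j-1}$ contributes $-U(c/2)/V$, by \eqref{ujump}.
\item The interval $[s_{j-1},t_j]$ contributes $cU'(c)/(2V)$, by \eqref{vu} and \eqref{crude}.
\end{itemize}
Their sum is $-f(c)/V$. Therefore
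\begin{equation}\label{uj}
u_j=p_j^0(t_j)-f(a_{j-1})/V+O_*(V^{-7/6}).
\end{equation}

Both $s_n-t_n$ and $t_{n+1}-s_n$ equal $a/(2V)+O_*(V^{-7/6})$. Expand $p_n^0(t_n)$ and $p_{n+1}^0(t_{n+1})$ about $s_n$, and insert \eqref{aj} and \eqref{uj} in \eqref{sym}. In $\Phi_1$ it is enough to use $\zeta=\omega_n(s_n)+O_*(1/V)$. The lemma follows with the odd function
\[
g=f(r_n^0)\Bigl[p_{n+1}^0-p_n^0+\frac{r_n^0}{2V}\bigl(U'(r_{n+1}^0)-U'(r_{n-1}^0)\bigr)\Bigr]+V^{-1/6}\Phi_1(\omega_n).\qedhere
\]
\end{proof}

\subsection{Averaging along the path}

The times $s_n$ depend on the thermal field. We therefore need a bound valid for all nearly straight fast paths at once. No ergodic property of the chain is required. Put
\begin{gather*}
L=\lceil V_0^{41/20}\rceil,\qquad \bar p_n=\tfrac12(p_n^0+p_{n+1}^0),\\
h_n(t)=Vt+n\delta(V)-\tfrac12\bigl(x_n^0(t)+x_{n+1}^0(t)\bigr).
\end{gather*}
From now on $V$ belongs to the grid $V_0^{-1}\mathbb Z\cap[V_0/2,2V_0]$.

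\begin{lemma}\label{aver}
Fix $\varepsilon>0$. For each $V$ let $G$ be a tame function such that $\langle(1-\bar p_n/V)G(\omega_n)\rangle$ is negligible. Outside an event of negligible probability,
\[
\sum_{n\in I}G(\omega_n(\tau_n))=O(V^\varepsilon\sqrt L)
\]
simultaneously for all $V$, all intervals $I\subset[1,n_*]$ of at most $L$ sites, and all times $\tau_n\in[0,E^2]$ for which the sequence $h_n(\tau_n)$, $n\in I$, has total variation at most $V$.
\end{lemma}

\begin{proof}
By Lemma~\ref{gibbs}(a), $\dot h_n=V-\bar p_n\ge V/2$. Let $T_n(h)$ be the inverse function, and let $G_n(h)=G(\omega_n(T_n(h)))$. Thus $T_n(h)$ is the time at which a probe with position $y=Vt-h$ crosses the point $\frac12(x_n^0+x_{n+1}^0)-n\delta$. Successive crossings are $O_*(1/V)$ apart.

\emph{The law at a crossing.} Adjoin the coordinate $y-x_0^0$ to the phase space. The extended flow preserves the product of $\mu$ and Lebesgue measure. Let $z$ be either $x_n^0$ or $\frac12(x_n^0+x_{n+1}^0)$. The hypersurface $y=z-n\delta$ is a graph over the original phase space, and its flux measure divided by $V$ is $(1-\dot z/V)\mu$.

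The passage map between two such hypersurfaces preserves flux. It is defined and injective on the trajectories satisfying Lemma~\ref{gibbs}(a), and these carry all but a negligible part of the flux. Fix $V$ and $I$, and start the probe at the first site of $I$ with the corresponding law. At every crossing in $I$ the configuration then has law $(1-\dot z/V)\mu$, up to a negligible error in total variation. In particular each $G_n$ has negligible mean.

\emph{Independence.} Take the crossing of $x_n^0-n\delta$ as the origin of time, and set $x_n^0=0$ there. The law $(1-p_n^0/V)\mu$ is a product. So the positions and velocities to the right of $n$ are independent of those to the left.

Consider two solutions that satisfy Lemma~\ref{gibbs}(a) and have the same data on the right. Iterating \eqref{lip} bounds their difference at the site $n+i$ by $E^C(\Lambda t^2)^i/(2i)!$. The probe reaches this site at a time $t=O_*(i/V)$, and the bound is then at most $E^CV^{-i}$. For $i\ge A/2$ this is negligible, and so are the differences of the velocities and of the crossing times.

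Hence the $G_j$ with $j\ge n+A$ change negligibly when the left data are resampled, outside a negligible event. The same holds with left and right exchanged. The mean of a product of boundedly many $G_j$ therefore factorizes, up to a negligible error, across any gap of length $3A$ between the indices.

\emph{Constant $h$.} Expand the moment of order $2M$ of $\sum_IG_n$. A term is negligible if one of its indices is farther than $3A$ from all the others. There are at most $C_M(LA)^M$ other terms, and each is $O_*(1)$. Since $M$ is arbitrary, Markov's inequality gives $|\sum_IG_n|\le V^\varepsilon\sqrt L$ outside a negligible event.

This also holds under $\mu$, because the density $1-\bar p_n/V$ exceeds $1/2$ outside a negligible set. By stationarity it holds for any fixed starting time. The sum is Lipschitz in the starting time, with constant $O_*(L)$. Take a union bound over $V$, $I$ and a grid of starting times of mesh $1/L$ in $[-2E^2,2E^2]$. This gives the estimate for all relevant constant $h$.

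\emph{Variable $h$.} The quantity $VG_n'(h)$ is the value at the crossing of $\dot G/(1-\bar p_n/V)$. This is a tame function of finitely many neighbouring coordinates, and its weighted mean is $\langle\dot G\rangle=0$. So the preceding argument applies to it as well. Write $h^{(n)}=h_n(\tau_n)$, and let $n_0$ be the first site of $I$. With all indices in $I$,
\[
\sum_nG_n(h^{(n)})=\sum_nG_n(h^{(n_0)})+\sum_{i}\int_{h^{(i)}}^{h^{(i+1)}}\sum_{n>i}G_n'(h)\,dh .
\]
The integrands are $O(V^{\varepsilon-1}\sqrt L)$, and the total length of integration is at most $V$.
\end{proof}

\subsection{Proof of the Theorem}

Apply Lemma~\ref{aver} with $\varepsilon=1/200$ to
\[
G=g-V^{-1}\bigl[f(r_n^0)(f(r_n^0)-f(r_{n-1}^0))-D\bigr]
\quad\text{and}\quad
\widehat G=\tfrac12(r_{n-1}^0+r_n^0)-\ell .
\]
Both functions are admissible. Indeed, $g$ is odd, while $\mu$ and $\bar p_n$ are invariant under the reversal. The other terms depend only on the lengths and have mean zero before the cutoff, whose effect is negligible.

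Initially (H) holds with strict inequalities, and $v=V_0+O_*(1/V)$ by \eqref{others}. Consider any interval $[0,t^*]$ on which (H) holds. Divide the stages into blocks of $L$. For a block starting at $s_{n_0}$, choose a grid value $V$ within $1/V_0$ of $v(s_{n_0})$.

Suppose that $|v-V|\le V^{-11/12}$ up to some time in this block. By Lemma~\ref{front} and \eqref{aj},
\[
x_n(s_n)=x_{n+1}(s_n)-m_n=\tfrac12(x_n^0+x_{n+1}^0)(s_n)-\tfrac12\delta+O_*(V^{-7/6}).
\]
By \eqref{path}, the increments of $h_n(s_n)$ are then $O_*(V^{-7/6})$. Their total over the block is $O_*(V^{53/60})\le V$. Lemmas~\ref{incr} and \ref{aver} give, in stage $n$,
\begin{equation}\label{block}
\begin{aligned}
v&=V-\frac{D(n-n_0)}{V^3}+O(V^{\varepsilon-2}\sqrt L)+O_*(LV^{-37/12}+V^{-1})\\
&=V-\frac{D(n-n_0)}{V^3}+O(V^{-0.97}).
\end{aligned}
\end{equation}
The first few stages and an unfinished stage are included in the term $O_*(V^{-1})$. Thus $|v-V|=O(V^{-0.95})$, which is much smaller than $V^{-11/12}$. The jumps of $v$ are $O_*(V^{-2})$, so the supposition cannot fail within the block.

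By \eqref{block}, $v^4$ changes in a block by $-4D(n-n_0)+O(V^{2.03})$. There are $O(V^{1.95})$ blocks. Hence in every stage up to $t^*$,
\begin{equation}\label{v4}
v^4/4=E^2-Dn+O(E^{1.99}).
\end{equation}

We now check that every inequality in (H) holds with room to spare.
\begin{itemize}
\item For $n\le n_*$, \eqref{v4} gives $v^4\ge(1+3\eta)E^2$.
\item For $j\ge n+1$, the quantities $p_j,r_j$ are within $O_*(1/V)$ of their reference values, by Lemma~\ref{front}.
\item By \eqref{crude}, $m_n\approx r_n^0/2$ for $n\ge1$. So $r_n$ and $r_{n-2}$ stay within $O_*(V^{-1/6})$ of $[1/(2A),2A]$. The length $r_{n-3}$ changes by $O_*(1/V)$ from its last value in the previous stage.
\item A thermal velocity appears in four successive stages in the roles $p_{n+1}$, $u$, $p_{n-2}$, $p_{n-3}$. In each it changes by $O_*(1/V)$, by \eqref{vu}, \eqref{ujump} and the equations of motion. For the last role the force is bounded by Lemma~\ref{rear}. So these velocities are at most $A+o(1)$ in modulus.
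\end{itemize}
By \eqref{ujump} and \eqref{vjump} these margins survive each change of pair. Moreover $n_*$ stages take a time $O_*(E^{3/2})<E^2$. By continuity, (H) holds through stage $n_*$.

Now \eqref{law} and the statements (1)--(3) follow from \eqref{v4}, (H) and \eqref{others}. Furthermore $V(s_n-s_{n-1})\approx\frac12(r_{n-1}^0+r_n^0)(s_n)$ for $n\ge2$. The estimate for $\widehat G$ shows that within a block
\[
s_n-s_{n_0}=(n-n_0)\ell/V+O_*(LV^{-7/6}).
\]
Summing over blocks and using \eqref{v4}, we get $s_n=\int_0^n\ell\,(2\mathcal E(y))^{-1/2}dy+O(E^{1.49})$. This is \eqref{time}.

Finally, the map $x_j(t)\mapsto-x_{-j}(-t)$ preserves the equations, the measure $\mu$ and the condition \eqref{cond}. It gives all the statements for negative $n$. \qed

\subsection{Comparison with the Gibbs distribution}

The peaks in Ref.~\cite{M} were found in histograms averaged over a finite time. The Theorem shows that isolated peaks occur within the Gibbs ensemble itself.

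\begin{corollary}
Fix $0<\beta<1/2$, and let $1\le T=o(E^{3/2})$. Under the assumptions of the Theorem, consider time averages over $[0,T]$. The average number of particles with kinetic energy in $[(1-\beta)E,(1+\beta)E]$ tends to $1$ in probability. The average number with kinetic energy above $\beta E$ but outside this interval tends to $0$.
\end{corollary}

\begin{proof}
By \eqref{time} only $o(E^2)$ stages occur. So $v^2/2=E+o(E)$, and all particles outside the pair have kinetic energy $o(E)$. By \eqref{crude}, $\chi=\pm1+o(1)$ except during a fraction $o(1)$ of each stage. At such times \eqref{pp} shows that one particle of the pair has velocity $(1+o(1))v$ and the other has velocity $o(v)$.
\end{proof}

The ensemble mean of the number of particles above $\beta E$ is only $O(Ne^{-\beta E/\theta})$. The far tail of the Gibbs distribution is therefore made up of rare, long-lived solitons, and a single one shows up as a peak for a very long time. Such a peak does not by itself indicate a non-Gibbs equilibrium.

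The Theorem has two limitations. It is asymptotic in $E$ and concerns longitudinal motion with nearest-neighbour forces, so it is not a quantitative fit to the 200-particle experiment. It also stops just above the energy $E/2$, because below that level \eqref{others} no longer excludes a faster pulse in the wake. The law suggests a total range of $E^2/D$ sites, but the last quarter of that range is not proved here.

Thus the soliton organization of the thermal field proposed in Ref.~\cite{M} holds in the high-energy tail at every positive temperature. A soliton observed with energy $E$ has doubled its energy by absorption over the preceding $(3/4+o(1))E^2/D$ sites, and it gives this energy back over the same distance. Each of the two processes takes a time asymptotic to $(2\sqrt2-1)\,\ell E^{3/2}/(3D)$.

\end{document}
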